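\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ESC}{\textsc{Edge Steiner Multicut}}
\newcommand{\EMC}{\textsc{Edge Multicut}}
\newcommand{\SetC}{\textsc{Set Cover}}
\newcommand{\ASAT}{\textsc{Almost 2-SAT}}
\newcommand{\mc}{\mathcal}
\newcommand{\sm}{\setminus}
\newcommand{\type}{\mathrm{type}}

\begin{document}

\title{Single-Exponential Algorithms for\\ \ESC{} and \EMC{}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An instance of \ESC{} consists of an undirected graph, $t$ terminal sets, and an integer $k$. The aim is to delete at most $k$ edges so that no terminal set stays inside one connected component. Terminal sets of size two give \EMC{}. Bringmann, Hermelin, Mnich, and van Leeuwen proved that the problem is fixed-parameter tractable for the parameter $k+t$. The fastest algorithm so far, due to Cygan et al., takes time $O^*(2^{O((k+t)\log(k+t))})$. We strengthen these results in three ways, each time by a deterministic algorithm:
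\begin{itemize}[noitemsep]
\item \ESC{} can be solved in time $O^*(2^t+2^{O(k)})$. The base $2$ of the first term can be lowered if and only if it can be lowered for \SetC{} on $t$ elements.
\item \EMC{} can be solved in time $O^*(2^{O(k)})$, for any number of terminal pairs. The previous bound was $O^*(2^{O(k\log k)})$.
\item \ESC{} remains fixed-parameter tractable when the parameter counts, besides $k$, only the terminal sets of size at least three.
\end{itemize}
The main tools are two branching procedures that gain information about the components of an unknown cut at a constant amortized number of bits per cut edge.
\end{abstract}

\section{Introduction}

A minimum cut between two nodes can be computed in polynomial time, but separating many pairs at once is $\mathsf{NP}$-hard. Bousquet et al.~\cite{BDT} and Marx and Razgon~\cite{MR} proved that the latter problem, \textsc{Multicut}, is fixed-parameter tractable in the size $k$ of the cut. Many other cut problems have since been classified, and attention has moved to their running times. A natural target is a \emph{single-exponential} dependence on the parameter. This has long been known for \textsc{Multiway Cut}~\cite{CLL,Xiao}, and it was recently achieved for \textsc{Minimum Bisection}~\cite{AKW,Kumabe}.

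In this paper we reach this target for the edge version of \textsc{Multicut} and for the following generalization, introduced by Klein et al.~\cite{KPRT}.

\medskip
\noindent\fbox{\begin{minipage}{.97\linewidth}
\ESC{}

\smallskip
\emph{Input:} An undirected graph $G=(V,E)$, terminal sets $T_1,\dots,T_t\subseteq V$, an integer $k$.

\emph{Question:} Is there a set $S\subseteq E$ with $|S|\le k$ such that no connected component of $G\sm S$ contains a whole terminal set?
\end{minipage}}
\medskip

We call such a set $S$ a \emph{solution}. Let $p=\max_i|T_i|$, so that $p=2$ is \EMC{}, and let $t_3$ be the number of terminal sets of size at least three. The notation $O^*$ hides factors polynomial in the input size.

Bringmann, Hermelin, Mnich, and van Leeuwen~\cite{BHML} classified the parameterized complexity of this problem and of its node deletion versions. Their main algorithmic theorem states that \ESC{} is fixed-parameter tractable for the parameter $k+t$, with running time $O^*(2^{O(k^2t\log k)})$. Cygan et al.~\cite{Lean} lowered this to $O^*(2^{O((k+t)\log(k+t))})$ using unbreakable tree decompositions. Suitable decompositions can now be built in single-exponential time~\cite{AKW,Kumabe}. However, Kumabe~\cite{Kumabe} points out that the dynamic program for \ESC{} still has too many states, and leaves a single-exponential algorithm open.

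\subsection{Our Contribution}

We prove three theorems, which Table~\ref{tab:results} compares with earlier work. All our algorithms are deterministic.

\begin{table}[t]
\centering\small
\begin{tabular}{ll|ll|l}
\toprule
constants & params & first bound & best previous bound & this paper\\
\midrule
--- & $k,t$ & $2^{O(k^2t\log k)}$ \cite{BHML} & $2^{O((k+t)\log(k+t))}$ \cite{Lean} & $2^t+2^{O(k)}$ (Thm.~\ref{thm:steiner})\\
$p=2$ & $k$ & $2^{O(k^3)}$ \cite{MR} & $2^{O(k\log k)}$ \cite{Chu} & $2^{O(k)}$ (Thm.~\ref{thm:multicut})\\
--- & $k,t_3$ & --- & $f(k)\,|V|^{O(t_3)}$ (by guessing) & $\mathsf{FPT}$ (Thm.~\ref{thm:mixed})\\
\bottomrule
\end{tabular}
\caption{Running times for \ESC{}, without polynomial factors.}
\label{tab:results}
\end{table}

\begin{theorem}\label{thm:steiner}
\ESC{} can be solved in time $O^*(2^t+2^{O(k)})$.
\end{theorem}

\begin{theorem}\label{thm:multicut}
\EMC{} can be solved in time $O^*(2^{O(k)})$.
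\end{theorem}

\begin{theorem}\label{thm:mixed}
\ESC{} is fixed-parameter tractable for the parameter $k+t_3$.
\end{theorem}

Note that the two terms in Theorem~\ref{thm:steiner} are added. The first comes from a covering subproblem, and we show that the best possible base for it is the same as for \SetC{} (Theorem~\ref{thm:setcover}). Theorem~\ref{thm:mixed} contains both the tractability theorem of Bringmann et al.\ and the tractability of \EMC{}. Sets of size three cannot be dropped from the parameter as well, since the problem is $\mathsf{W}[1]$-hard for the parameter $k$ when $p=3$~\cite{BHML}.

A solution can have up to $k+1$ components, so guessing the component of a node costs about $\log k$ bits. Our proofs avoid this cost with two procedures.
\begin{itemize}
\item The first takes a family of node sets and finds, in every member that meets an unknown connected set $A$, a node of $A$ (Lemma~\ref{lem:witness}). It pays a constant number of bits for each such member and for each edge leaving $A$. Members that miss $A$ cost nothing, so we can afford to run it on every component of a solution.
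\item The second uses $O(k)$ bits to leave every node of the graph with at most two candidates among the components that contain a given set of roots (Lemma~\ref{lem:two}). It works in rounds. The region where three candidates survive a round has a boundary no larger than the increase of a flow potential in that round, and this increase pays for the next round.
\end{itemize}

\subsection{Related Work}

The outline of our proof of Theorem~\ref{thm:steiner} comes from the second proof of Bringmann et al.~\cite[Section~4]{BHML}. They split a solution into a part that separates representatives of the terminal sets and a part made of important separators, and treat the latter as a covering problem. We replace their use of treewidth reduction for the former part.

Branching at the boundary of a furthest minimum cut goes back to Chen et al.~\cite{CLL}. Anand et al.~\cite{AKW} and Kumabe~\cite{Kumabe} enumerate the small intersections of one connected set with a given node set in single-exponential time. This is close to the case of singletons in Lemma~\ref{lem:witness}. Related bounds appear in work on fault-tolerant reachability~\cite{BCR} and on all-subsets important separators~\cite{ALLS}.

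The proof of Theorem~\ref{thm:multicut} follows the plan of Marx and Razgon~\cite{MR}: iterative compression, removal of shadows, reduction to two choices per node, and \ASAT{}. Chu et al.~\cite{Chu} obtained the running time $O^*(2^{O(k\log k)})$, also for node deletion. The single-exponential sampling of important edge separators that we use is an idea of Lokshtanov and Marx~\cite{LM}. Sums of isolating cuts are a familiar bound for \textsc{Multiway Cut}; see, e.g.,~\cite{CCF}. What we add are Lemma~\ref{lem:partition}, for guessing how the compression set is partitioned, and Lemma~\ref{lem:two}, which replaces the reduction to bipedal instances.

In other directions, there are fixed-parameter algorithms for weighted \textsc{Multicut}~\cite{KMPSW} and for \EMC{} in almost-linear time~\cite{Local}. For constant $p$, \textsc{Steiner Multicut} has a $2$-approximation in time $O^*(2^{O(k)})$~\cite{OW}.

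\subsection{Organization}

Section~\ref{sec:easy} sets up notation and standard tools. Sections~\ref{sec:steiner}, \ref{sec:multicut}, and~\ref{sec:mixed} prove Theorems~\ref{thm:steiner}, \ref{thm:multicut}, and~\ref{thm:mixed}, respectively. Section~\ref{sec:discussion} lists open problems.

\section{Easy and Known Results}\label{sec:easy}

Graphs may have parallel edges. We write $n=|V|$ and $[m]=\{1,\dots,m\}$. For $A\subseteq V$, let $\delta(A)$ be the set of edges with exactly one end in $A$, let $d(A)=|\delta(A)|$, and let $N(A)$ be the set of nodes outside $A$ with a neighbor in $A$. A subscript indicates a graph other than $G$. A node set is \emph{connected} if it is nonempty and induces a connected subgraph. We identify components with their node sets.

We assume that $G$ is connected. Otherwise, we discard the terminal sets that meet two components, and find the optimum in each component by trying all budgets up to $k$. We also assume $t\ge1$, $1\le k\le|E|$, and $|T_i|\ge2$ for all $i$, since the other cases are trivial.

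\paragraph{Minimum cuts.}
For $X\subseteq B\subseteq V$, let
\[
\lambda(X,B)=\min\{d(C): X\subseteq C\subseteq B\}.
\]
A set attaining this minimum is a \emph{minimizer} for $(X,B)$. As $d$ is submodular, there is a unique smallest and a unique largest minimizer, and a maximum flow computation finds both. The value $\lambda(X,B)$ does not decrease when $X$ grows or $B$ shrinks. It strictly increases if we add to $X$ a node outside the largest minimizer, or remove from $B$ a node of the smallest minimizer (keeping $X\subseteq B$). These facts and the next lemma also hold in disconnected graphs.

\begin{lemma}\label{lem:push}
If $R$ is a minimizer for $(X,B)$ and $C\supseteq X$, then $d(C\cup R)\le d(C)$.
\end{lemma}
\begin{proof}
We have $X\subseteq C\cap R\subseteq B$, so $d(C\cap R)\ge d(R)$. Now use $d(C\cup R)+d(C\cap R)\le d(C)+d(R)$.
\end{proof}

\paragraph{Important sets.}
Let $\emptyset\ne Y\subseteq V$. A connected set $C\subseteq V\sm Y$ is \emph{$Y$-important} if there is no connected set $C'$ with $C\subsetneq C'\subseteq V\sm Y$ and $d(C')\le d(C)$. The $Y$-important sets that contain a node $v$ are exactly the $v$-sides of the important $v$--$Y$ edge separators of Marx~\cite{Marx}. Hence the standard bound reads as follows.

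\begin{theorem}[\cite{CLL,MR}]\label{thm:important}
Every node lies in at most $4^c$ sets $C$ that are $Y$-important and satisfy $d(C)\le c$. All $Y$-important sets with $d(C)\le k$ can be listed in time $O^*(4^k)$.
\end{theorem}

We call $Y$ a \emph{guard} if no connected subset of $V\sm Y$ contains a terminal set. Given $Y$ and $S\subseteq E$, a component of $G\sm S$ is \emph{main} if it meets $Y$, and \emph{free} otherwise.

\begin{definition}
A set $S$ of at most $k$ edges is \emph{normal} (for $Y$) if
\begin{enumerate}[label=\textup{(N\arabic*)},noitemsep]
\item every edge of $S$ joins two different components of $G\sm S$, at least one of which is main;
\item every free component is $Y$-important.
\end{enumerate}
\end{definition}

By (N1), the boundaries of the free components are pairwise disjoint subsets of $S$. The next lemma is the usual pushing argument~\cite{BHML,MR}.

\begin{lemma}\label{lem:normal}
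If $Y$ is a guard and there is a solution, then there is a normal solution.
\end{lemma}
\begin{proof}
Among the smallest solutions, choose $S$ with the fewest nodes in main components. If an edge of $S$ violates (N1), then restoring it either changes no component or merges two free ones. As $Y$ is a guard, this would give a smaller solution.

Suppose that a free component $C$ is not $Y$-important, and let $C'$ be as in the definition. Put $S'=(S\sm\delta(C))\cup\delta(C')$, so $|S'|\le|S|$. A component of $G\sm S'$ either lies in $C'$ and avoids $Y$, or is disjoint from $C'$. In the second case it uses no edge of $S$, and so lies in a component of $G\sm S$. Thus $S'$ is a solution, and its main components lie in those of $S$ and avoid $C'$. But $C'$ contains a neighbor of $C$, which is in a main component of $G\sm S$ by (N1). This contradicts the choice of $S$.
\end{proof}

\paragraph{Branching by questions.}
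We present branching steps as polynomial-time \emph{procedures} that ask yes/no questions about unknown sets, and we analyze them assuming true answers. Suppose that a procedure asks at most $\ell$ questions and gets at most $a$ negative answers. To use it in an algorithm, we run it on every answer string of length $\ell$ with at most $a$ negative entries. We abort any run that exceeds its bounds or reaches an undefined step. The resulting list of outputs contains the output for the true answers. For every $0<\varepsilon\le1$, the number of runs is
\begin{equation}\label{eq:runs}
\sum_{i\le a}\binom{\ell}{i}\;\le\;\varepsilon^{-a}(1+\varepsilon)^{\ell}.
\end{equation}
Other runs may return meaningless outputs, so our soundness arguments never assume true answers.

\section{Single-Exponential Time for Parameter \texorpdfstring{$k+t$}{k+t}}\label{sec:steiner}

This section proves Theorem~\ref{thm:steiner}. We would like to replace each terminal set by a pair of its nodes that the solution separates. We first give a procedure for finding such nodes. We then show that the terminal sets for which it fails can be treated independently.

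\subsection{Finding Witnesses}

\begin{lemma}\label{lem:witness}
Let $A$ be an unknown connected set. Suppose that we are given a node $a\in A$ and a family $\mc U$ of node sets, and let $h$ be the (unknown) number of members of $\mc U$ that meet $A$. There is a procedure that identifies these members and finds a node of $A$ in each. It gets at most $2d(A)$ negative and at most $d(A)+2h$ positive answers.
\end{lemma}
\begin{proof}
A member of $\mc U$ is \emph{open} until a node has been recorded for it. Let $T$ be the union of the currently open members. We maintain a growing set $X$ and a shrinking set $B$, initially $X=\{a\}$ and $B=V$, such that
\begin{equation}\label{eq:inv}
A\cup X\subseteq B,\qquad d(A\cup X)\le d(A),\qquad X\cap T\subseteq A.
\end{equation}
Note that $X$ need not be a subset of $A$. In each iteration we compute the smallest minimizer $M$ for $(X,B)$ and distinguish two cases.

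\medskip\noindent\textbf{Case 1:} $M$ contains a node $v\in T$. Ask whether $v\in A$. If so, record $v$ for all open members that contain it. If not, then $v\notin X$ by~\eqref{eq:inv}, and we remove $v$ from $B$. Both actions preserve~\eqref{eq:inv}.

\medskip\noindent\textbf{Case 2:} $M\cap T=\emptyset$. Then $\lambda(X,B\sm T)=\lambda(X,B)$. Let $R$ be the largest minimizer for $(X,B\sm T)$, and replace $X$ by $R$. This preserves~\eqref{eq:inv}, by Lemma~\ref{lem:push} with $C=A\cup X$. If $N(R)\cap B=\emptyset$, then stop. Otherwise, pick $v\in N(R)\cap B$ and ask whether $v\in A$. If so, add $v$ to $X$; if not, remove $v$ from $B$. Again~\eqref{eq:inv} is preserved.

\medskip
When we stop, the connected set $A\subseteq B$ meets $R$ and avoids $N(R)$. Hence $A\subseteq R\subseteq V\sm T$, and no open member meets $A$.

To count the answers, let $\lambda=\lambda(X,B)$ and let $\mu$ be the number of edges between $X$ and $V\sm B$. Neither number ever decreases, and $\mu\le\lambda\le d(A)$ by~\eqref{eq:inv}. A negative answer raises $\lambda$ in Case~1 and raises $\mu$ in Case~2. So there are at most $2d(A)$ negative answers.

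Call an iteration \emph{productive} if it records a node or raises $\lambda$. There are at most $d(A)+h$ productive iterations, and every iteration in Case~1 is one of them. Consider an iteration in Case~2 with a positive answer. If the next iteration is in Case~1, charge the answer to that iteration. Otherwise,
\[
\lambda(R\cup\{v\},B)=\lambda(R\cup\{v\},B\sm T)>d(R)
\]
by the maximality of $R$. Then the current iteration is productive, and we charge the answer to it. No iteration is charged twice, so Case~2 gets at most $d(A)+h$ positive answers. Case~1 gets at most $h$.
\end{proof}

As a first consequence, small cuts can partition a node set in only few ways.

\begin{lemma}\label{lem:partition}
Let $S$ be an unknown set of at most $k$ edges, and let $Y\subseteq V$ be given. There is a procedure that finds the partition of $Y$ induced by the components of $G\sm S$. It gets at most $4k$ negative and at most $2k+2|Y|$ positive answers.
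\end{lemma}
\begin{proof}
While some $a\in Y$ is in no class found so far, apply Lemma~\ref{lem:witness} to the component $A$ of $a$ and the singletons of $Y$. Over all components, the values $d(A)$ sum to at most $2k$ and the values $h$ sum to $|Y|$.
\end{proof}

\subsection{Splitting a Solution}

Let $S$ be a normal solution for a guard $Y$. By (N1) and the connectivity of $G$, every free component is adjacent to at least one main component and to no other free one. We call it \emph{pendant} if it is adjacent to exactly one main component. Write $S=S'\uplus S''$, where $S''$ is the union of the boundaries of the pendant components.

\begin{lemma}\label{lem:split}
Let $S$ be an unknown normal solution for a given guard $Y$. Let $T_1,\dots,T_s$ be some of the terminal sets, with given nodes $y_i\in T_i\cap Y$. There is a procedure that finds the partition of $Y$ induced by $G\sm S$, a set $I\subseteq[s]$, and nodes $w_i\in T_i$ for $i\in I$, such that
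\begin{enumerate}[label=\textup{(\arabic*)},noitemsep]
\item $S'$ separates $w_i$ from $y_i$ for every $i\in I$;
\item $T_i$ meets a pendant component for every $i\in[s]\sm I$.
\end{enumerate}
It gets at most $10k$ negative and at most $5k+2|Y|+2s$ positive answers.
\end{lemma}
\begin{proof}
Let $A_1,\dots,A_r$ be the main components. By Lemma~\ref{lem:partition}, we learn each set $A_j\cap Y$, and thus the index $j(i)$ with $y_i\in A_{j(i)}$.

Assign every free component that is not pendant to exactly two of the main components adjacent to it. Let $A_j^+$ be the union of $A_j$ and the components assigned to it. This set is connected, and $\delta(A_j^+)\subseteq S$. By (N1), each edge of $S$ has one end in exactly one of the sets $A_j^+$ and the other end in at most two. Hence $\sum_j d(A_j^+)\le3k$.

For $j=1,\dots,r$, apply Lemma~\ref{lem:witness} to $A_j^+$ and those sets $T_i$ with $j(i)\ne j$ for which no node has been found yet. Let $I$ be the set of indices for which a node $w_i$ is found. Each $T_i$ counts towards $h$ at most once. So these calls get at most $6k$ negative and $3k+2s$ positive answers in total.

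The component of $y_i$ in $G\sm S'$ consists of $A_{j(i)}$ and some pendant components. It is disjoint from $A_j^+$ for all $j\ne j(i)$, which proves~(1). Since $S$ is a solution, $T_i$ meets a component other than $A_{j(i)}$. Unless this component is pendant, it lies in some $A_j^+$ with $j\ne j(i)$, and then $i\in I$. This proves~(2).
\end{proof}

\subsection{The Algorithm}

Pick $y_i\in T_i$ for every $i\in[t]$. Then $Y=\{y_1,\dots,y_t\}$ is a guard. Following~\cite{BHML}, let $\type(C)=\{i: T_i\cap C\ne\emptyset\}$ for $C\subseteq V\sm Y$. The set $\delta(C)$ cuts $T_i$ for each $i\in\type(C)$, because $y_i\notin C$. For $J\subseteq[t]$, let $g(J)$ be the minimum of $\sum_{C\in\mc C}d(C)$ over all families $\mc C$ of $Y$-important sets whose types cover $J$, or $\infty$ if there is no such family.

\begin{lemma}\label{lem:table}
The table of all values $\min\{g(J),k+1\}$ can be computed in time $O^*(2^t+4^k)$.
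\end{lemma}
\begin{proof}
For $c\in[k]$, let $\mc E_c$ consist of all subsets of types of $Y$-important sets $C$ with $d(C)=c$. We compute these families by listing the important sets with Theorem~\ref{thm:important}, marking their types, and passing the marks down the subset lattice. Let $\mc F_c=\{J:g(J)\le c\}$. Then $\mc F_0=\{\emptyset\}$ and
\[
\mc F_c=\{\emptyset\}\cup\bigcup_{b=1}^{c}\{J_1\cup J_2: J_1\in\mc E_b,\ J_2\in\mc F_{c-b},\ J_1\cap J_2=\emptyset\}.
\]
Each term of the union is the support of the subset convolution of two $0/1$ functions on $2^{[t]}$. Such a convolution can be computed in time $O^*(2^t)$~\cite{BHKK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steiner}]
Compute the table of Lemma~\ref{lem:table}. Consider the following procedure for an unknown normal solution $S$. It applies Lemma~\ref{lem:split} with $s=t$, and then applies Lemma~\ref{lem:partition} to $S'$ and the node set $\{y_i,w_i:i\in I\}$. In total it gets at most $14k$ negative and $7k+8t$ positive answers.

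List the outputs of all runs. Keep those in which, for every $i\in I$, we have $w_i\in T_i$ and the final partition puts $y_i$ and $w_i$ into different classes. For each output kept, find a smallest edge set $S_0$ that separates all classes from one another, if there is one of size at most $k$. After identifying each class into one node, this is \textsc{Edge Multiway Cut}, which can be solved in time $O^*(2^k)$~\cite{Xiao}. Accept if $|S_0|+g([t]\sm I)\le k$ for some output.

If we accept, then $S_0$ together with the boundaries of a family attaining $g([t]\sm I)$ is a solution. Conversely, a ``yes''-instance has a normal solution $S$ by Lemma~\ref{lem:normal}. In the run with true answers we have $|S_0|\le|S'|$. The pendant components are $Y$-important, their boundaries partition $S''$, and their types cover $[t]\sm I$. Hence $g([t]\sm I)\le|S''|$, and we accept.

By~\eqref{eq:runs}, there are at most $\varepsilon^{-14k}(1+\varepsilon)^{21k+8t}$ runs. For every fixed $\eta>1$, a suitable choice of $\varepsilon$ bounds this by $\eta^t\,2^{O(k)}$. Take $\eta=\sqrt2$. Since $2^{t/2}c^k\le2^t+c^{2k}$ for every $c$, the total time is $O^*(2^t+2^{O(k)})$.
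\end{proof}

\subsection{Equivalence with \textsc{Set Cover}}

In \SetC{} we are given a family of subsets of a universe of size $u$, with no bound on their sizes, and ask whether at most $\ell$ of them cover the universe. Recent preprints report that the Set Cover Conjecture is false~\cite{CMZ,KKN}. We therefore state the tightness of our dependence on $t$ as an equivalence, which needs no hypothesis.

\begin{theorem}\label{thm:setcover}
For every $\gamma\ge1$, the following are equivalent:
\begin{enumerate}[label=\textup{(\alph*)},noitemsep]
\item for every fixed $\beta>\gamma$, \SetC{} can be solved in time $O^*(\beta^u)$;
\item for every fixed $\beta>\gamma$, \ESC{} can be solved in time $O^*(\beta^t+2^{O(k)})$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (a), and choose $\beta_0>\gamma$ and $\eta>1$ with $\beta_0\eta<\beta$. We run the algorithm above without the table. To test whether $g(J)\le c$ for some $c\le k$, try all $2^c$ sequences $(c_1,\dots,c_\ell)$ of positive integers with sum at most $c$. Add new elements $z_1,\dots,z_\ell$ to $J$, and create the set $(\type(C)\cap J)\cup\{z_i\}$ for every $i$ and every $Y$-important $C$ with $d(C)=c_i$. A cover by $\ell$ sets uses exactly one set for each $z_i$. So $g(J)\le c$ if and only if such a cover exists for some sequence.

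Each instance has at most $t+k$ elements and $k4^kn$ sets. The total time is therefore $O^*((\beta_0\eta)^t\kappa^k)$ for a constant $\kappa$. If $\kappa^k\le(\beta/(\beta_0\eta))^t$, this is $O^*(\beta^t)$. Otherwise $t=O(k)$, and it is $O^*(2^{O(k)})$.

Assume (b), and consider an instance of \SetC{}; we may assume $\ell\le u$. Fix an integer $q$. Guess $\ell\bmod q$ sets of the cover and remove their elements. Replace the family by all unions of at most $q$ of its sets, and the budget by $k=\lfloor\ell/q\rfloor$. As in~\cite[Section~7.2]{BHML}, form a star with one leaf per set. Each element gives a terminal set, consisting of the center and the leaves whose sets contain the element. Solutions correspond to covers, so we need time $O^*(\beta^u+2^{O(u/q)})$. This is $O^*(\beta^u)$ for a large enough constant $q$.
\end{proof}

\section{Single-Exponential Time for Terminal Pairs and Parameter \texorpdfstring{$k$}{k}}\label{sec:multicut}

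We now prove Theorem~\ref{thm:multicut}. Iterative compression provides a guard of size at most $k+1$, and Lemma~\ref{lem:partition} provides a node in each main component. We first narrow the main components that can contain any given node down to two. We then expose the free components. What remains is an instance of \ASAT{}.

\subsection{Two Candidates per Node}

The key statement is the following.

\begin{lemma}\label{lem:two}
Let $A_1,\dots,A_r$ be unknown pairwise disjoint connected sets in a connected graph $G$, and let nodes $a_j\in A_j$ be given. There is a procedure that finds sets $B_j\supseteq A_j$ such that no node lies in three of them. It asks at most $8\sum_jd(A_j)$ questions.
\end{lemma}

We need two supporting lemmas. The first encloses one unknown set, and certifies its own cost by a minimum cut.

\begin{lemma}\label{lem:enclose}
Let $H$ be any graph and let $X\subseteq A\subseteq B\subseteq V(H)$, where $X$ and $B$ are given and every component of $H[A]$ meets $X$. There is a procedure that finds sets $P,R$ with $X\subseteq P\subseteq A\subseteq R\subseteq B$ and $\lambda_H(P,R)=d_H(R)$. It asks at most $2d_H(R)$ questions.
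\end{lemma}
\begin{proof}
Start with $P=X$, and let $R$ always denote the largest minimizer for the current pair $(P,B)$ in $H$. While there is a node $v\in N_H(R)\cap B$, ask whether $v\in A$. If so, add $v$ to $P$; if not, remove $v$ from $B$. Throughout, $P\subseteq A\subseteq B$. At the end, every component of $H[A]$ meets $R$ and avoids $N_H(R)$, so $A\subseteq R$. Since $R$ is a minimizer, $\lambda_H(P,R)=d_H(R)$.

A negative answer leaves $R$ unchanged. A positive answer increases $d_H(R)$, and by Lemma~\ref{lem:push} the new largest minimizer contains the old one. Thus each node removed from $B$ is still in $N_H(R)$ at the end. So, for the final $R$, there are at most $d_H(R)$ answers of each kind.
\end{proof}

\begin{lemma}\label{lem:three}
Let $R_1,\dots,R_r$ be node sets in a graph $H$. Let $U$ be the set of nodes that lie in at least three of them, and let $Q_j=R_j\sm\bigcup_{i\ne j}R_i$. Then
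\[
d_H(U)+\sum_jd_H(Q_j)\le\sum_jd_H(R_j).
\]
\end{lemma}
\begin{proof}
Let $J_v=\{j:v\in R_j\}$. An edge $uv$ contributes $|J_u\triangle J_v|$ to the right side. The sets $U,Q_1,\dots,Q_r$ are disjoint, so it contributes at most $2$ to the left side, and it contributes $0$ if $J_u=J_v$. If it contributes $2$, then $J_u$ and $J_v$ are different singletons, or one is a singleton and the other has at least three elements. In both cases $|J_u\triangle J_v|\ge2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Let $K=\sum_jd(A_j)$. We maintain growing sets $X_j$ and shrinking sets $B_j$ with $X_j\subseteq A_j\subseteq B_j$. Initially, $X_j=\{a_j\}$ and $B_j=V\sm\{a_i:i\ne j\}$. A node is \emph{crowded} if it lies in at least three sets $B_j$, and \emph{settled} if it lies in no set $B_j\sm X_j$. A settled node stays settled and lies in at most one $B_j$. Let $W$ be the set of crowded nodes. We work in rounds, with the invariant that
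\begin{equation}\label{eq:settled}
\text{at the start of a round, all nodes of $N(W)\cup X_1\cup\dots\cup X_r$ are settled.}
\end{equation}
This holds initially, since $W$ is then empty or equal to $V\sm\{a_1,\dots,a_r\}$.

\medskip\noindent\textbf{A round.}
If $W=\emptyset$, we are done. Otherwise, write $E(U)$ for the set of edges with at least one end in a node set $U$. Let $H$ be the graph with nodes $W\cup N(W)$ and edges $E(W)$.
\begin{enumerate}
\item For each $j$, apply Lemma~\ref{lem:enclose} in $H$ to the intersections of $X_j,A_j,B_j$ with $V(H)$, obtaining $P_j$ and $R_j$. Add $P_j$ to $X_j$, and remove $W\sm R_j$ from $B_j$. Let $U$ be the set of nodes in at least three sets $R_j$.
\item For each $v\in N(U)$ and each $j$ with $v\in B_j$, ask whether $v\in A_j$. Accordingly, add $v$ to $X_j$ or remove it from $B_j$.
\item For all $i\ne j$, remove $X_i$ from $B_j$.
\end{enumerate}
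Lemma~\ref{lem:enclose} applies in Step~1. Indeed, $A_j\cap N(W)\subseteq X_j$ by~\eqref{eq:settled}, and a path in $G[A_j]$ from a node of $W$ to $a_j\notin W$ reaches $N(W)$ along edges of $H$.

After Step~1, the set of crowded nodes is $U\subseteq W$. So Step~2 asks at most $2|N(U)|\le2d(U)$ questions, and it settles $N(U)$. Step~3 settles all nodes of the sets $X_j$. From now on, unprimed symbols refer to the start of the round and primed symbols to its end. The new set of crowded nodes is $W'=U\sm\bigcup_jX_j'$. Hence $N(W')\subseteq N(U)\cup\bigcup_jX_j'$, and~\eqref{eq:settled} holds for the next round.

\medskip\noindent\textbf{The potential.}
For $F\subseteq E$, define
\[
\Lambda(F)=\sum_j\min\{|\delta(C)\cap F|: X_j\subseteq C\subseteq B_j\}.
\]
This value is monotone in $F$ and never decreases over time. Taking $C=A_j$ shows that $\Lambda(E)\le K$. Moreover, for any node set $D$,
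\begin{equation}\label{eq:add}
\Lambda(E)=\Lambda(E(D))+\Lambda(E\sm E(D))\quad\text{whenever all nodes of $N(D)$ are settled.}
\end{equation}
To see this, note that $C\cap N(D)$ is then the same for all $C$ between $X_j$ and $B_j$. So $\delta(C)\cap E(D)$ depends only on $C\cap D$, and $\delta(C)\sm E(D)$ depends only on $C\sm D$. These two parts of $C$ can be chosen independently.

Let $\Delta=\Lambda'(E)-\Lambda(E)$ be the \emph{gain} of the round, and let $\rho=\sum_jd_H(R_j)$. We claim that
\begin{equation}\label{eq:round}
\rho\le\Lambda(E(W))+\Delta,\qquad d(U)\le\Delta,\qquad\Lambda'(E(W'))\le2\Delta.
\end{equation}

For the first inequality, note that $B_j\cap N(W)=X_j\cap N(W)\subseteq R_j$. So every $C$ between $X_j'$ and $B_j'$ satisfies $P_j\subseteq C\cap V(H)\subseteq R_j$. Hence $\Lambda'(E(W))\ge\sum_j\lambda_H(P_j,R_j)=\rho$. Applying~\eqref{eq:add} with $D=W$ before and after the round gives $\Delta\ge\Lambda'(E(W))-\Lambda(E(W))$, and the inequality follows.

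For the second, let $Q_j$ be as in Lemma~\ref{lem:three}. By~\eqref{eq:settled}, a node of $X_j$ lies in no $B_i$ with $i\ne j$. Thus $X_j\cap V(H)\subseteq Q_j\subseteq B_j$, and so $\sum_jd_H(Q_j)\ge\Lambda(E(W))$. Since $U\subseteq W$, Lemma~\ref{lem:three} yields
\[
d(U)=d_H(U)\le\rho-\Lambda(E(W))\le\Delta.
\]

For the third, choose sets $C_j$ between $X_j'$ and $B_j'$ that attain $\Lambda'(E\sm E(U))$. As $X_j$ avoids $W\supseteq U$, the set $C_j\sm U$ lies between $X_j$ and $B_j$. An edge outside $E(U)$ leaves $C_j\sm U$ exactly if it leaves $C_j$. An edge of $E(U)$ leaves $C_j\sm U$ only if it belongs to $\delta(U)$ and its end in $N(U)$ lies in $C_j$. That end is now settled, so this happens for at most one $j$. Therefore
\[
\Lambda(E)\le\sum_jd(C_j\sm U)\le\Lambda'(E\sm E(U))+d(U).
\]
Using $W'\subseteq U$ and~\eqref{eq:add} with $D=U$ at the end of the round, we conclude that
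\[
\Lambda'(E(W'))\le\Lambda'(E(U))=\Lambda'(E)-\Lambda'(E\sm E(U))\le\Delta+d(U)\le2\Delta.
\]

\medskip\noindent\textbf{Summing up.}
Let $\Lambda_0$ be the initial value of $\Lambda(E)$. The gains sum to at most $K-\Lambda_0$. If a round has gain $0$, then $d(U)=0$. As $G$ is connected and $a_1\notin U$, this means $U=\emptyset$, and the procedure ends. So there are at most $K+1$ rounds.

By~\eqref{eq:round}, a round asks at most $2\rho+2d(U)\le2\Lambda(E(W))+4\Delta$ questions. Here $\Lambda(E(W))$ is at most $\Lambda_0$ in the first round, and at most twice the previous gain in each later round. The total is at most $2\Lambda_0+8(K-\Lambda_0)\le8K$.
\end{proof}

\subsection{Covering the Free Components}

Let $S$ be normal for $Y$, and let $D_S$ be the set of nodes that lie in main components and are incident to $S$. We say that $Z\subseteq V\sm Y$ \emph{fits} $S$ if $Z$ contains all free components and avoids $D_S$. The next lemma derandomizes the sampling of Lokshtanov and Marx~\cite{LM}, which selects an important set $C$ with probability $4^{-d(C)}$. We prove it in the form that we need.

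\begin{lemma}\label{lem:shadow}
Given $Y\ne\emptyset$ and $k$, one can list in time $O^*(2^{O(k)})$ a family of subsets of $V\sm Y$ that contains, for every normal $S$, a set that fits $S$.
\end{lemma}
\begin{proof}
Let $C_1,\dots,C_\nu$ be the $Y$-important sets with $d(C_i)\le k$, so $\nu\le4^kn$. Put $m_c=2k4^c$, and let $q$ be the least prime above $\max\{\nu,m_k\}$. A \emph{slot} of \emph{weight} $c\in[k]$ is a pair $(c,x)$ with $0\le x<m_c$. Given $\alpha\in[q-1]$ and $\beta\in[q]$, place $C_i$ in the slot
\[
\bigl(c,\ ((\alpha i+\beta)\bmod q)\bmod m_c\bigr),\qquad\text{where } c=d(C_i).
\]
For uniformly random $\alpha,\beta$, two different sets with boundary size $c$ share a slot with probability at most $1/m_c$~\cite{CW}. The number of sets $J$ of slots with total weight $w(J)\le k$ is at most
\[
\sum_J8^{k-w(J)}=8^k\prod_{c=1}^k(1+8^{-c})^{m_c}\le8^k\exp\Bigl(\sum_{c\ge1}2k\,2^{-c}\Bigr)=8^ke^{2k},
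\]
where the first sum ranges over all sets of slots. By~\cite{NSS}, we can construct in time $2^{O(k)}\nu^{O(1)}$ a family $\mc F$ of subsets of $[\nu]$ such that, for any two disjoint subsets of $[\nu]$ of size at most $k$, some member contains the first and avoids the second. For all $\alpha,\beta$, all $J$ with $w(J)\le k$, and all $F\in\mc F$, output the union of the sets $C_i$ with $i\in F$ whose slot is in $J$.

Let $S$ be normal. Call $C_i$ \emph{good} if it is a free component, and \emph{bad} if it meets $D_S$. No set is both. All free components occur among the $C_i$, and their boundary sizes sum to at most $k$. In particular, there are at most $k$ good sets. Since $|D_S|\le2k$, Theorem~\ref{thm:important} shows that at most $m_c$ bad sets have boundary size $c$. So each good set shares its slot with at most one bad set in expectation.

Hence, for some $\alpha,\beta$, the set $J$ of slots of good sets holds at most $k$ bad sets. We have $w(J)\le k$, and some $F\in\mc F$ selects all good sets and none of these bad sets. The corresponding output fits $S$.
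\end{proof}

\subsection{Reduction to \textsc{Almost 2-SAT}}

Let $\mc P$ be a family of terminal pairs with guard $Y$, and let $Z\subseteq V\sm Y$. Let $B_1,\dots,B_r$ be node sets such that no node lies in three of them. By adding nodes to $B_1$, we assume that every node lies in at least one.

The \emph{blocks} are the components of $G[Z]$ and the singletons of $V\sm Z$. As $Y$ is a guard, no block contains a pair of $\mc P$. For each block $b$, fix a node $v_b\in b$ and let $L(b)=\{j:v_b\in B_j\}$. We define a weighted 2-CNF formula $\Phi$ with a variable $x_{b,j}$ for each block $b$ and each $j\in L(b)$. Its clauses are:
\begin{itemize}[noitemsep]
\item for each block $b$, the \emph{block clause} $\bigvee_{j\in L(b)}x_{b,j}$, of weight $d(b)$;
\item for each edge between different blocks $b,b'$ and all $i\in L(b)$, $j\in L(b')$ with $i\ne j$, a separate clause $\lnot x_{b,i}\vee\lnot x_{b',j}$, of weight $1$;
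\item for each pair of $\mc P$, with nodes in blocks $b$ and $b'$, and all $j\in L(b)\cap L(b')$, the clause $\lnot x_{b,j}\vee\lnot x_{b',j}$, of weight $k+1$.
\end{itemize}
A \emph{deletion set} is a set $\Gamma$ of clauses of total weight at most $k$ whose removal makes $\Phi$ satisfiable.

\begin{lemma}\label{lem:formula}
\begin{enumerate}[label=\textup{(\arabic*)},noitemsep]
\item From a deletion set $\Gamma$ one can compute in polynomial time a set of at most $k$ edges that separates all pairs of $\mc P$ and contains $\delta(b)$ for every block $b$ whose block clause is in $\Gamma$.
\item Let $S$ be a normal set that separates all pairs of $\mc P$, with main components $A_1,\dots,A_r$. If $A_j\subseteq B_j$ for all $j$ and $Z$ fits $S$, then all free components are blocks, and some deletion set contains all their block clauses.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take an assignment that satisfies all clauses outside $\Gamma$. Give each block $b$ whose block clause is not in $\Gamma$ a label $j$ such that $x_{b,j}$ is true. Delete the edges that leave unlabeled blocks and the edges between blocks with different labels. Edges of the first kind are paid for by the block clauses in $\Gamma$. Each edge of the second kind has a falsified clause of its own, which must be in $\Gamma$. So at most $k$ edges are deleted. Each remaining component is an unlabeled block or a union of blocks with the same label. It contains no pair, since no block does and all clauses of the third kind are satisfied.

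(2) The neighbors of a free component lie in $D_S$, so it is a component of $G[Z]$. Any other component of $G[Z]$ consists of nodes of main components outside $D_S$, and thus is incident to no edge of $S$. Hence every block $b$ that is not a free component lies in one set $A_j$, and then $j\in L(b)$. Set $x_{b,j}$ to true exactly if $b\subseteq A_j$. This falsifies the block clauses of the free components, one clause for each edge between two different main components, and nothing else. By (N1), the total weight of these clauses is $|S|\le k$.
\end{proof}

Razgon and O'Sullivan~\cite{RO} solve \ASAT{} in time $O^*(15^k)$: they find at most $k$ clauses whose removal makes a given 2-CNF formula satisfiable, if such clauses exist. Representing weights by repeated clauses, we can find a deletion set in this time. (Repetitions can be avoided by replacing each copy of $l\vee l'$ with $(l\vee z)\wedge(\lnot z\vee l')$ for a new variable $z$.)

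\begin{proof}[Proof of Theorem~\ref{thm:multicut}]
We use iterative compression~\cite{RSV} and insert the edges one at a time. If an intermediate graph has no solution, then neither has $G$. Otherwise, its solution and the next edge form a set $S_0$ of at most $k+1$ edges that separates all pairs in the next graph. So we may assume that such a set $S_0$ is given. As in Section~\ref{sec:easy}, we treat each component that contains a pair separately, and so assume that the graph is connected. Let $Y$ contain one end of each edge of $S_0$. A connected set that avoids $Y$ lies in one component of $G\sm S_0$, so $Y$ is a guard.

For an unknown normal solution $S$, apply Lemma~\ref{lem:partition} to $Y$. This yields a node in each main component. Then apply Lemma~\ref{lem:two} to the main components, whose boundary sizes sum to at most $2k$. Together these procedures ask $O(k)$ questions, so they have $2^{O(k)}$ runs. For every output $(B_1,\dots,B_r)$ in which no node lies in three sets, and every set $Z$ from Lemma~\ref{lem:shadow}, build $\Phi$ and search for a deletion set.

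Any deletion set gives a solution by Lemma~\ref{lem:formula}(1). Conversely, a ``yes''-instance has a normal solution by Lemma~\ref{lem:normal}. For the true answers and a fitting $Z$, a deletion set exists by Lemma~\ref{lem:formula}(2). The total time is $O^*(2^{O(k)})$.
\end{proof}

\section{Tractability for Parameter \texorpdfstring{$k+t_3$}{k+t3}}\label{sec:mixed}

To prove Theorem~\ref{thm:mixed}, we combine the previous two sections. A pendant component may now serve terminal pairs and larger terminal sets at once, so its cost cannot be looked up in a separate table. Instead, we solve \ASAT{} with several budgets.

Consider a digraph whose deletable arcs are divided into classes, each with its own budget, where the budgets sum to at most $k$. A $u$--$v$ cut is \emph{feasible} if it consists of deletable arcs and respects every budget. A cut $C'$ \emph{dominates} a cut $C$ if it has at most as many arcs in each class, and every node reachable from $u$ after deleting $C$ is reachable from $u$ after deleting $C'$. Kratsch et al.\ list all undominated inclusion-wise minimal feasible cuts, which gives the following.

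\begin{theorem}[{\cite[Section~4]{KLMPW}}]\label{thm:budget}
In time $O^*(2^{O(k^2\log k)})$ one can list $2^{O(k^2\log k)}$ feasible $u$--$v$ cuts such that every inclusion-wise minimal feasible $u$--$v$ cut is dominated by one of them.
\end{theorem}

We combine this with the reduction from \ASAT{} to \textsc{Digraph Pair Cut} of Kratsch and Wahlstr\"om~\cite{KW}.

\begin{lemma}\label{lem:budget}
Suppose that the deletable clauses of a 2-CNF formula are divided into classes whose budgets sum to at most $k$. In time $O^*(2^{O(k^3\log k)})$ one can decide whether the formula can be made satisfiable by deleting clauses within these budgets.
\end{lemma}
\begin{proof}
By iterative compression over the clauses, we may assume that we know an assignment that falsifies at most $k+1$ clauses. After negating variables, it is the all-false assignment. For each falsified clause, branch on deleting it (if its budget allows) or on forcing one of its variables to be true. Every other clause contains a negative literal.

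Build a digraph on the variables and a root $o$, with undeletable arcs from $o$ to the forced variables. A clause $\lnot x\vee y$ becomes an arc $(x,y)$. A clause $\lnot x\vee\lnot y$, where possibly $x=y$, becomes an arc $(x,z)$ to a new node $z$ and a \emph{forbidden pair} $\{z,y\}$. Arcs inherit their deletability and class from their clauses. The variables reachable from $o$ are exactly those that the implications force to be true. So we seek an arc set $F$, within the budgets, after whose deletion no forbidden pair has both nodes reachable from $o$.

If $F=\emptyset$ does not work, take a forbidden pair with both nodes reachable, and guess a node $v$ of it that $F$ cuts off. Let $C\subseteq F$ be a minimal $o$--$v$ cut. Apply Theorem~\ref{thm:budget} to $v$--$o$ cuts in the reversed digraph, and let $C'$ be a listed cut that dominates $C$. By minimality, the head of each arc of $C$ can reach $v$ after deleting $C$, and hence also after deleting $C'$. So no path from $o$ that avoids $C'$ uses an arc of $C$. It follows that $(F\sm C)\cup C'$ is also a valid choice for $F$.

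We therefore branch over the listed cuts, delete the chosen one, and lower the budgets. The chosen cut is nonempty, so the recursion has depth at most $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
Let $\mc P$ be the terminal pairs, and let $T_1,\dots,T_s$ with $s=t_3$ be the other terminal sets. By Theorem~\ref{thm:multicut}, find at most $k$ edges that separate all pairs of $\mc P$, or answer ``no''. Let $Y$ contain one end of each of these edges and a node $y_i\in T_i$ for each $i\in[s]$. Then $Y$ is a guard and $|Y|\le k+s$.

For an unknown normal solution, apply Lemma~\ref{lem:split} to $T_1,\dots,T_s$ and Lemma~\ref{lem:two} to the main components. Then choose $Z$ from the family of Lemma~\ref{lem:shadow}. This gives $O^*(2^{O(k+s)})$ branches. Discard a branch unless $w_i\in T_i\sm\{y_i\}$ for all $i\in I$ and no node lies in three sets $B_j$. Add the pairs $\{y_i,w_i\}$ to $\mc P$, which keeps $Y$ a guard, and build $\Phi$. Give the block clause of a block $b\subseteq V\sm Y$ the type $\{i\in[s]:T_i\cap b\ne\emptyset\}$. All other clauses have empty type.

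The instance has a solution if and only if, in some branch, there is a deletion set whose types cover $[s]\sm I$. Indeed, given such a deletion set, the edge set of Lemma~\ref{lem:formula}(1) separates all old and new pairs. For each $i\in[s]\sm I$, it also contains the boundary of a block that meets $T_i$ and avoids $y_i$. Conversely, take a normal solution and the branch with true answers and a fitting $Z$. The deletion set of Lemma~\ref{lem:formula}(2) then has the required types by Lemma~\ref{lem:split}(2).

To find such a deletion set, divide the clauses of weight at most $k$ into at most $k2^s$ classes by weight and type. Guess how many clauses are deleted from each class. All weights are positive, so there are at most $(k2^s+1)^k$ guesses. Keep a guess if its total weight is at most $k$, the types it uses cover $[s]\sm I$, and no number exceeds the size of its class. Deleting further clauses preserves satisfiability. It therefore suffices to treat the guessed numbers as budgets and apply Lemma~\ref{lem:budget}, with all clauses outside the used classes undeletable. The total time is $O^*(2^{O(k^3\log k+kt_3)})$.
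\end{proof}

\section{Discussion}\label{sec:discussion}

We gave single-exponential algorithms for \ESC{} with parameter $k+t$ and for \EMC{} with parameter $k$. We also showed that terminal pairs need not be counted in the parameter. We did not optimize the constants in the exponents or the polynomial factors, and the former are large.

Several questions remain. The first is whether Theorem~\ref{thm:mixed} can be made single-exponential, or at least be proved with running time $O^*(2^{O(k)}f(t_3))$. The main loss in our proof comes from the cuts with several budgets.

The second concerns node deletion. \textsc{Node Steiner Multicut} is $\mathsf{W}[1]$-hard for the parameter $k+t$~\cite{BHML}, but \textsc{Node Multicut} might still be solvable in time $O^*(2^{O(k)})$. Our accounting uses that a deleted edge touches at most two components, whereas a deleted node can touch many.

The third is whether weighted \EMC{}~\cite{KMPSW} has a single-exponential algorithm. Lemmas~\ref{lem:witness}, \ref{lem:partition}, and~\ref{lem:two} apply to every cut with at most $k$ edges, optimal or not, and so remain available. The pushing argument of Lemma~\ref{lem:normal} would have to be replaced.

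\end{document}
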